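\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Star polymers with long arms]{The radius of a self-avoiding star polymer with long arms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study star polymers made of $N$ mutually avoiding self-avoiding walks of length $T$ on the honeycomb lattice. For all $N\le T$ we prove the Daoud--Cotton law: the radius is $N^{1/4}T^{3/4+o(1)}$, and there are $N^{2/3}r^{4/3}T^{o(1)}$ monomers within distance $r$ of the center. For $\log T\ll N\le T^{1-\eps}$ we show that the free energy is $N^2\log T$ up to constant factors. The same method gives des Cloizeaux's law $\rho^{3+o(1)}$ for the free energy of a polymer solution of density $\rho$. It also gives the exponents $3/2$ and $1/2$ for the free energy and the density of the slightly supercritical self-avoiding walk. The proofs build on recent results of OpenAI about critical honeycomb walks.
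\end{abstract}

\maketitle

\section{Introduction}

A long polymer in a good solvent is usually modeled by a self-avoiding walk; see de Gennes \cite{dG79} for the physics and Madras and Slade \cite{MS93} for the mathematics. In the plane, a walk of length $T$ should have size $T^{3/4}$, as predicted by Flory and by Nienhuis \cite{Nie82}. The main progress has been on the honeycomb lattice. Duminil-Copin and Smirnov \cite{DCS12} showed that its connective constant is $\mu=\sqrt{2+\sqrt2}$. Glazman and Manolescu \cite{GM20} and Krachun and Panagiotis \cite{KP23} obtained quantitative bounds on bridges. Recent preprints of OpenAI \cite{O1,O2,O3} prove that the diameter of the walk is $T^{3/4+o(1)}$.

Much of polymer physics concerns chains that compete for space. A basic example is the star polymer, in which $N$ arms of length $T$ are attached to a common center. The blob argument of Daoud and Cotton \cite{DC82}, carried out in the plane, predicts
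\begin{equation}\label{eq:DC}
R\approx N^{1/4}T^{3/4},\qquad M(r)\approx N^{2/3}r^{4/3},
\end{equation}
where $R$ is the radius and $M(r)$ counts the monomers within distance $r$ of the center. Duplantier \cite{Dup86} predicted that for fixed $N$ the number of stars grows like
\begin{equation}\label{eq:Dup}
\mu^{NT}\,T^{(4+27N-9N^2)/64}.
\end{equation}

Mueller and Neuman \cite{MN23} proved the first formula in \eqref{eq:DC}, up to logarithms, for weakly self-avoiding Brownian arms with $T\le N$. That is the unswollen regime, where the arms overlap heavily, and the exponent comes from balancing Gaussian stretching against an averaged repulsion. Here we treat strictly self-avoiding arms in the opposite regime $N\le T$, where each arm is swollen by its own self-avoidance.

Two related predictions concern polymers at positive density. According to des Cloizeaux \cite{dC75,dG79}, a planar solution of long chains with small density $\rho$ has free energy of order $\rho^3$ per unit area. Also, a walk in a large box becomes dense when its fugacity exceeds $1/\mu$. On the square lattice this transition was studied by Whittington and Guttmann \cite{WG90}, Madras \cite{Mad95}, and Duminil-Copin, Kozma and Yadin \cite{DKY14}. Hyperscaling predicts that the free energy vanishes there with exponent $2\cdot\frac34$. We prove both predictions on the honeycomb lattice.

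We now define the model. Tile the plane with equilateral triangles of side one, with one family of sides horizontal. The honeycomb lattice has a vertex at the center of each triangle, and two vertices are adjacent when their triangles share a side. A \emph{walk} $\omega$ is a finite sequence of distinct vertices, each adjacent to the next. Its length $|\omega|$ is the number of vertices.

Let $o_1,\dots,o_N$ be the centers of $N$ consecutive upward-pointing triangles in a row, and place the origin halfway between $o_1$ and $o_N$. A \emph{star} is an $N$-tuple of disjoint walks $\omega^{(1)},\dots,\omega^{(N)}$ of length $T$, where $\omega^{(i)}$ starts at $o_i$. Let $Q_{N,T}$ be the uniform measure on stars. As in \cite{MN23}, we measure the radius by a median,
\[
R_t=\operatorname{med}\Big\{\max_{j\le t}|\omega^{(i)}_j| : i=1,\dots,N\Big\},\qquad t\le T,
\]
by which we mean the $\lceil N/2\rceil$-th smallest value. Let $M(r)$ be the number of vertices of the star within distance $r$ of the origin.

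\begin{theorem}\label{thm-radius}
For every $\eps>0$ there are $c>0$ and $T_0$ with the following property. If $T\ge T_0$ and $1\le N\le T$, then with $Q_{N,T}$-probability at least $1-\exp(-N^2T^c)$,
\begin{itemize}
\item[\textbf{(i)}] $N^{1/4}T^{3/4-\eps}\le R_T\le N^{1/4}T^{3/4+\eps}$,
\item[\textbf{(ii)}] for all $r\in[N,N^{1/4}T^{3/4}]$,
\[
T^{-\eps}N^{2/3}r^{4/3}\le M(r)\le T^{\eps}N^{2/3}r^{4/3}.
\]
\end{itemize}
\end{theorem}

Theorem \ref{thm-z} below complements this by counting stars. It confirms the quadratic dependence on $N$ in \eqref{eq:Dup}, up to a constant factor in the exponent, when $\log T\ll N\le T^{1-\eps}$.

Next, let $Y_{k,T}(R)$ be $\mu^{-kT}$ times the number of sets of $k$ disjoint walks of length $T$ in the square $[0,R]^2$.

\begin{theorem}\label{thm-solution}
There is a constant $C$, and for every $\eps\in(0,\frac12)$ there is $\rho_0>0$, such that the following holds for all $k,T,R$. If the density $\rho=kT/R^2$ satisfies $T^{-1/2+\eps}\le\rho\le\rho_0$, then
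\[
\rho^{3+\eps}\le-\frac{1}{R^2}\log Y_{k,T}(R)\le C\rho^3 .
\]
\end{theorem}

The density $T^{-1/2}$ is the one at which chains begin to overlap. For $k=1$ the theorem says that squeezing a walk into a box of side $R$ costs entropy $T^3/R^4$, up to a factor $\rho^{o(1)}$.

Finally, for $s>0$ let $\Xi_R(s)=\sum_\omega(e^s/\mu)^{|\omega|}$, where the sum runs over the walks in $[0,R]^2$. Let $P_{R,s}$ be the corresponding probability measure.

\begin{theorem}\label{thm-dense}
There is $c>0$, and for every $\eps\in(0,\frac12)$ there is $s_0>0$, such that for each $s\in(0,s_0]$,
\begin{itemize}
\item[\textbf{(i)}] $cs^{3/2}\le R^{-2}\log\Xi_R(s)\le s^{3/2-\eps}$ for all large $R$,
\item[\textbf{(ii)}] $P_{R,s}\big(cs^{1/2}\le|\omega|/R^2\le s^{1/2-\eps}\big)\to1$ as $R\to\infty$.
\end{itemize}
\end{theorem}

These results have two limitations. They rest on the preprints \cite{O1,O2,O3}, whose relevant statements are collected in Theorem \ref{thm-input}, and so they do not cover other lattices or the Brownian model of \cite{MN23}. Also, because of the factors $T^{\pm\eps}$, Theorem \ref{thm-radius} detects the dependence on $N$ only when $N$ is at least a small power of $T$.

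Throughout, $c$ and $C$ are positive absolute constants that may change from line to line. Any other dependence is indicated.

\section{Strategy}\label{sec-strategy}

The overall plan comes from \cite{MN23}. We bound the partition function from below, and we bound from above the contributions of stars that are too small or too large. In \cite{MN23} these bounds come from a change of drift, the Cauchy--Schwarz inequality, and Gaussian tails. Here their roles are played by Propositions \ref{prop-corridor}, \ref{prop-compress} and \ref{prop-stretch}, in that order.

The \emph{weight} of a walk is $\wt(\omega)=\mu^{-|\omega|}$, and the empty walk has weight one. The weight of a tuple of walks is the product of their weights, and the weight of a set of configurations is the sum. Cutting a walk into consecutive disjoint subwalks therefore preserves its weight. Self-avoiding polygons are weighted in the same way.

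A \emph{lattice line} is a straight line made of sides of the tiling, and a \emph{port} is the midpoint of such a side. Walks cross lattice lines only at ports. A \emph{path} is a walk extended by half an edge at each end, so that it runs between two distinct ports. It has the weight of the walk.

A \emph{bridge} is a path from a horizontal lattice line to a higher one that otherwise stays strictly between them. We count bridges from a fixed starting port. A bridge is \emph{irreducible} if no horizontal lattice line between its ends is crossed exactly once. Every bridge is a concatenation of irreducible ones in a unique way. In a strip of $j$ rows, let $B_j$ be the weight of the bridges across it, and let $A_j$ be the weight of the paths from a fixed bottom port back to the bottom line.

\begin{theorem}[OpenAI]\label{thm-input}
There is a constant $C_0$ such that the following hold.
\begin{itemize}
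\item[\textbf{(a)}] The set of all walks in a given disc of radius $r\ge2$, including the empty one, has weight at most $r^{C_0}$.
\item[\textbf{(b)}] Let $\delta,A>0$. For all large $m$, the walks of length $m$ from a given vertex whose diameter is not in $[m^{3/4-\delta},m^{3/4+\delta}]$ have weight at most $m^{-A}$.
\item[\textbf{(c)}] For $r\ge2$, the families of $a$ disjoint polygons that surround a given vertex of the tiling, and stay within distance $r$ of it, have weight at most $\exp(C\log r-ca^2/\log r)$.
\item[\textbf{(d)}] $\cos(3\pi/8)A_j+B_j=1$ and $cj^{-1/4}\le B_j\le Cj^{-1/4}$.
\item[\textbf{(e)}] The weights of the irreducible bridges form a probability measure. Under it, the diameter $D$, height $H$ and length $L$ satisfy, for $t\ge1$,
\begin{gather*}
P(D>t)\le Ct^{-3/4},\\
1-Ee^{-H/t}\ge ct^{-3/4},\qquad 1-Ee^{-L/t}\ge ct^{-9/16}.
\end{gather*}
\end{itemize}
\end{theorem}

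Part (a) is the full-box bound of \cite[Section 3]{O1}, summed over the starting vertex. Part (b) is \cite[Theorem 1.1]{O1} combined with (a). The bound in (c) is stated in \cite[Section 2.4]{O1}, which takes it from a companion paper. There it concerns polygons separating two marked points on a cylinder, with the cylinder's size in place of $r$. If that size is a large multiple of $r$, our disc embeds around one marked point and misses the other, which gives (c). Part (d) is \cite[Theorem 1.1]{O3}. Part (e) is in \cite[Section 2]{O2}, and its first sentence goes back to Kesten \cite{Kes63}.

Our first estimate concerns compression. Given $m$, cut each walk of a tuple into consecutive \emph{segments} of length $m$, followed by a shorter remainder. Divide the plane into square \emph{cells} of side $m^{3/4}$. Given $\delta$, call a segment \emph{irregular} if its diameter is not in $[m^{3/4-\delta},m^{3/4+\delta}]$. Call it \emph{crowded} if more than $m^{6\delta}$ segments start in the cell where it starts. A segment is \emph{bad} if it is irregular or crowded.

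\begin{prop}\label{prop-compress}
Let $\delta\in(0,\frac1{10})$, $\theta\in(0,1)$ and $m\ge m_0(\delta,\theta)$. Fix $k\ge1$ starting vertices and lengths $t_1,\dots,t_k$, and put $n=\sum_i\lfloor t_i/m\rfloor$. Among the $k$-tuples of disjoint walks with these starting vertices and lengths, those with at least $\theta n$ bad segments have weight at most $m^{Ck}e^{-n}$.
\end{prop}

The second estimate concerns stretching. It is a simple consequence of (a) and (b), related to the force--extension law in \cite{O2}.

\begin{prop}\label{prop-stretch}
Let $\delta\in(0,\frac1{10})$, $m\ge m_0(\delta)$ and $n>0$, and fix $k\ge1$ starting vertices. The $k$-tuples of walks from these vertices with total length at most $mn/2$, and with diameters summing to at least $2m^{3/4+\delta}(n+k)$, have weight at most $m^{Ck}e^{-n}$.
\end{prop}

The third estimate lets a walk follow a corridor at a constant cost per width. Coordinates $(x,y)$ are translated so that the starting port is $(\phi(0),0)$.

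\begin{prop}\label{prop-corridor}
There are $c_1\in(0,1)$ and an integer $C_1\ge1$ with the following property. Put $w_0=16C_1$. Let $w:[0,\infty)\to[w_0,\infty)$ be nondecreasing, and let $\phi:[0,\infty)\to\mathbb R$ be $1/C_1$-Lipschitz. For every $p\ge1$ there is a set of bridges from $(\phi(0),0)$, of weight at least $c_1^p$, such that
\begin{itemize}
\item[\textbf{(i)}] each bridge lies in the region $|x-\phi(y)|\le w(y)/4$,
\item[\textbf{(ii)}] each bridge is a concatenation of $p$ bridges, called blocks. A block starting at height $y$ has height between $w(y)/w_0$ and $w(y)$, and length at least $(w(y)/w_0)^{4/3}$.
\end{itemize}
\end{prop}

Here is a heuristic account of how the exponents arise. By Proposition \ref{prop-compress}, packing $L$ monomers into a disc of radius $r$ costs about $L^3/r^4$. By Proposition \ref{prop-stretch}, stretching them to total extent $S$ costs about $S^4/L^3$. For a star, $L=NT$ and $S\approx Nr$. The two costs agree when $r=N^{1/4}T^{3/4}$, and then both equal $N^2$. So we need a family of stars whose cost is not much more than $N^2$.

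Let $Z_{N,T}$ be the weight of all stars, that is, $\mu^{-NT}$ times their number.

\begin{theorem}\label{thm-z}
The following bounds hold.
\begin{itemize}
\item[\textbf{(i)}] For $T\ge2$ and $1\le N\le T$,
\[
\log Z_{N,T}\ge-CN^2\log(2T/N).
\]
\item[\textbf{(ii)}] For every $\eps>0$ there are $c_\eps,C_\eps>0$ such that, for large $T$ and $C_\eps\log T\le N\le T^{1-\eps}$,
\[
\log Z_{N,T}\le-c_\eps N^2\log T .
\]
\end{itemize}
\end{theorem}

Mutual avoidance enters our upper bounds through two lemmas. A \emph{wedge} is a sector of angle $60^\circ$ bounded by two lattice half-lines. A \emph{crossing} of a wedge is a path from one of its sides to the other that otherwise stays in its interior. Let $\mathbb T_g$ be the vertex set of the tiling, dilated by the integer $g$ about a fixed vertex.

\begin{lemma}\label{lem-wedge}
Let $\omega$ be a walk of diameter $D$, and let $1\le g\le D/100$. Then $\omega$ contains a crossing of a wedge with apex $v\in\mathbb T_g$, such that every point of $\omega$ is at distance between $D/5$ and $3D$ from $v$.
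\end{lemma}

This elementary fact is proved in the appendix.

\begin{lemma}\label{lem-reflect}
Consider $q\ge1$ disjoint annuli centered at the apex of a wedge, all within distance $r\ge2$ of it. The innermost one may be a disc. Let $X_j$ be the weight of the $J$-tuples of disjoint crossings contained in the $j$-th annulus, where $J\ge1$. Then
\[
\prod_{j=1}^qX_j\le r^{CJq}\exp\big(-c(Jq)^2/\log r\big).
\]
\end{lemma}

Turning crossings into polygons by reflection is an idea from \cite{O1}, where crossings of a slab are used to control the repeated visits of one walk to a ball. Wedges let us treat many scales at once, and this is what produces the factor $\log T$ in Theorem \ref{thm-z}(ii).

We deduce the theorems in Sections \ref{sec-star} and \ref{sec-dense}. The upper bounds are proved in Section \ref{sec-upper}, and the corridor estimate in Section \ref{sec-corridor}.

\section{Proofs of Theorems \ref{thm-radius} and \ref{thm-z}}\label{sec-star}

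There are two bridges of length two. Each crosses one row, with horizontal displacement $\frac12$ or $-\frac12$. We call them the right step and the left step.

\begin{proof}[Proof of Theorem \ref{thm-z}(i)]
Start arm $i$ at the port below $o_i$, and translate coordinates so that this port has abscissa $i$. Begin the arm with $2w_0N$ steps. The first $2i(w_0-1)$ go right, and the others alternate right and left. Whenever arm $i$ steps right, so does arm $i+1$, so these pieces are disjoint. Arm $i$ is now at abscissa $iw_0$, and we call the current height zero.

Continue arm $i$ by Proposition \ref{prop-corridor}, with
\begin{gather*}
w(y)=w_0+\frac{y}{C_1N},\qquad \phi(y)=i\,w(y),\\
p=\lceil2w_0C_1N\log(2T/N)\rceil .
\end{gather*}
The $N$ corridors are disjoint. Each block multiplies $w$ by a factor between $1+(w_0C_1N)^{-1}$ and $1+N^{-1}$. So the final value of $w$ lies between $2w_0T/N$ and $T^C$, and the final height lies between $T$ and $T^C$.

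Keeping only the first $T$ vertices of each arm gives a star. By Theorem \ref{thm-input}(a), the possible discarded parts have weight at most $T^C$ per arm. Hence
\[
Z_{N,T}\ge\big(\mu^{-4w_0N}c_1^pT^{-C}\big)^N .
\]
Since $\log T\le CN\log(2T/N)$, this proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-z}(ii)]
For small $c$, the disc of radius $c\sqrt{NT}$ about the origin contains fewer than $NT/2$ vertices. So at least $N/2$ arms leave it. Put $r_j=1000^jN$, and let $q$ be the largest integer with $3r_q\le c\sqrt{NT}$. Since $N\le T^{1-\eps}$, we have $q\ge c\eps\log T$ for large $T$.

For each such arm and each $1\le j\le q$, stop the arm at its first vertex outside the disc of radius $3r_j$. Keep the part that begins at its last earlier vertex in the disc of radius $r_j$. These $q$ subwalks are disjoint and occur in the order of $j$. The $j$-th has diameter between $2r_j$ and $7r_j$.

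Apply Lemma \ref{lem-wedge} to the $j$-th subwalk, with $g=r_j/100$. The apex is within distance $25r_j$ of the origin, so at most $C$ wedges can occur. Thus, for each $j$, some $J=\lceil cN\rceil$ arms have disjoint crossings of a common wedge. These crossings lie at distances in $[\frac25r_j,21r_j]$ from its apex, and these $q$ intervals are disjoint. All wedges are equivalent under symmetries of the lattice, so Lemma \ref{lem-reflect} applies to the weights of the $q$ tuples, with $r=T^2$.

There are at most $(C2^N)^q$ choices of wedges and of sets of arms. Removing the chosen crossings leaves at most $N+Jq$ walks in the disc of radius $2T$. Each contributes at most $(2T)^{C_0}$. Therefore
\[
\log Z_{N,T}\le CNq\log T-\frac{cN^2q^2}{\log T}\le Nq\,(C\log T-c\eps N).
\]
This proves (ii) if $C_\eps$ is large enough.
\end{proof}

The next lemma says that no part of a typical star pays much more for compression or stretching than the cost of the whole star.

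\begin{lemma}\label{lem-budget}
Let $\eps\in(0,1)$, let $T$ be large, and let $1\le N\le T$. With $Q_{N,T}$-probability at least $1-\exp(-N^2T^{\eps/20})$, the following holds for every $k\ge1$ and every family of $k$ disjoint nonempty subwalks of the arms. If $L$ is their total length and $S$ is the sum of their diameters, then
\begin{equation}\label{eq:stretch}
S^4\le T^\eps(N^2+k)L^3 .
\end{equation}
If they all lie within distance $r\ge1$ of the origin, then
\begin{equation}\label{eq:compress}
L^3\le T^\eps(N^2+k)r^4 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\eta=\eps/10$ and $\delta=\eta/20$. Choose an integer $m_0$ that works in Proposition \ref{prop-stretch}, and in Proposition \ref{prop-compress} with $\theta=\frac12$. Fix $k$, and for each subwalk fix its arm, starting time, starting vertex and length. There are at most $T^{Ck}$ choices. Put $F=T^\eta(N^2+k)$.

We always have $S\le L$ and $L\le Cr^2$. So both inequalities hold if $L\le2m_0F$. Otherwise let $m=\lfloor L/(2F)\rfloor$. Then $m_0\le m\le T^2$ and $2F\le L/m\le4F$.

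Apply Proposition \ref{prop-stretch} with $n=8F$. Outside a set of families of weight at most $T^{Ck}e^{-F}$,
\[
S\le18\,m^{3/4+\delta}F\le18\,T^{2\delta}L^{3/4}F^{1/4},
\]
which implies \eqref{eq:stretch}.

The family has at least $L/m-k\ge F$ segments. By Proposition \ref{prop-compress}, outside another set of weight at most $T^{Ck}e^{-F}$, at least half of them are not crowded. These start in at least $\frac12Fm^{-6\delta}\ge\frac12FT^{-12\delta}$ different cells. On the other hand, a disc of radius $r$ meets at most $C(1+r^2m^{-3/2})$ cells. Since $FT^{-12\delta}\ge T^{8\delta}$ is large,
\[
r^4\ge c\,m^3F^2T^{-24\delta}\ge c\,L^3F^{-1}T^{-24\delta},
\]
which implies \eqref{eq:compress}.

The rest of the star consists of at most $N+k$ walks in the disc of radius $2T$. So the exceptional stars have weight at most
\[
\sum_{k\ge1}T^{C(N+k)}\exp\big(-T^\eta(N^2+k)\big)\le\exp(-N^2T^\eta/2).
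\]
Divide by $Z_{N,T}$ and use Theorem \ref{thm-z}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-radius}]
We may assume $\eps<1$, and we work on the event of Lemma \ref{lem-budget}.

At least $N/2$ arms lie within distance $R_T$ of the origin. By \eqref{eq:compress}, $(NT/2)^3\le2T^\eps N^2R_T^4$, which gives the lower bound in (i).

For an integer $t\in[N,T]$, apply \eqref{eq:stretch} to the first $t$ vertices of all the arms. Here $L=Nt$ and $S\ge N(R_t-N)/2$. Since $N\le N^{1/4}t^{3/4}$, we get
\begin{equation}\label{eq:Rt}
R_t\le T^{\eps/2}N^{1/4}t^{3/4}.
\end{equation}
Taking $t=T$ completes the proof of (i).

For the lower bound in (ii), put $\tau=(rT^{-\eps/2})^{4/3}N^{-1/3}$, so that $\tau\le T$. If $\tau\ge N$, then \eqref{eq:Rt} gives $R_{\lfloor\tau\rfloor}\le r$, and so $M(r)\ge N\tau/4$. If $\tau<N$, the same bound holds, because the first $\lceil N/2\rceil$ vertices of every arm are within distance $N\le r$ of the origin. In both cases
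\[
M(r)\ge\tfrac14T^{-2\eps/3}N^{2/3}r^{4/3}.
\]

For the upper bound we must allow for arms that leave the disc and return. Consider the maximal subwalks inside the disc of radius $3r$, and keep those that visit the disc of radius $r$. Suppose there are $k$ of them, with total length $L\ge M(r)$. Each one that is not an entire arm has diameter at least $r$. So if $k>2N$, then $S\ge kr/2$, and combining \eqref{eq:stretch} with \eqref{eq:compress} gives
\[
(kr/2)^4\le T^{2\eps}(N^2+k)^2(3r)^4 .
\]
It follows that $k\le CT^\eps N$ in all cases. Now \eqref{eq:compress} gives $M(r)^3\le CT^{2\eps}N^2r^4$, which proves (ii).
\end{proof}

\section{Proofs of Theorems \ref{thm-solution} and \ref{thm-dense}}\label{sec-dense}

\begin{proof}[Proof of Theorem \ref{thm-solution}]
The hypothesis implies $T\ge\rho^{-2}$, so $T$ and $R$ are large when $\rho_0$ is small. It also implies
\begin{equation}\label{eq:sizes}
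R^2\le kT^{3/2},\qquad R^2\rho^3=kT\rho^2\ge kT^{2\eps}\ge R^{2\eps}.
\end{equation}

\emph{Upper bound on $Y_{k,T}(R)$.} Put $m=\lfloor\rho^{-2-\eps/2}\rfloor$ and $\delta=\eps/100$. Then $T/m\ge T^\eps$, so the number $n$ of segments satisfies
\[
n\ge kT/(2m)\ge kT^\eps/2\ge\rho^{-2\eps}/2 .
\]
Since $R^2=kT/\rho$, the number of cells meeting the square is at most
\[
C(1+R^2m^{-3/2})\le Cn\rho^{\eps/4}\le\tfrac12nm^{-6\delta}.
\]
So in every configuration at least half of the segments are crowded. The set of starting vertices can be chosen in at most $(CR^2/k)^k\le T^{2k}$ ways. Proposition \ref{prop-compress} gives
\[
Y_{k,T}(R)\le T^{Ck}e^{-n}\le e^{-n/2}\le\exp(-R^2\rho^{3+\eps}).
\]

\emph{Lower bound on $Y_{k,T}(R)$.} We build one long walk that runs up and down parallel lanes. Put $\xi=\eta\rho^{-3/2}$ and $p=\lfloor R/(5\xi)\rfloor$, where $\eta$ is a small absolute constant chosen below. For small $\rho_0$ we have $\xi\ge w_0$, and \eqref{eq:sizes} shows that $p/\log R$ is as large as we wish.

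Start at abscissa $0$ and take $2w_0$ right steps. Then add $p$ blocks by Proposition \ref{prop-corridor}, with $\phi(y)=w(y)=\min(w_0+y/C_1,\xi)$. The width reaches $\xi$ after at most $C\log\xi\le p/2$ blocks. The resulting bridges lie in $0\le x\le5\xi/4$ and end at an abscissa of at least $3\xi/4$. They have height at most $R/4$ and length at least $\frac p2(\xi/w_0)^{4/3}$. There are at most $CR^2$ possible endpoints, so some endpoint is shared by a set of these bridges of weight at least $e^{-Cp}$.

Take two bridges from this set. Follow the first by the second, reversed and rotated by $180^\circ$ about the common endpoint. We call the result a lane. All lanes run from $(0,0)$ to the same port $(a,h)$, where $3\xi/2\le a\le5\xi/2$ and $h\le R/2$, and they stay in $[0,a]\times[0,h]$.

Place $p$ lanes side by side with gaps of width one, reflecting every second lane from top to bottom. Consecutive lanes then have ends at neighboring ports, which we join by a path of three vertices above or below the lanes. We obtain walks that fit in $[0,R]^2$, have a common starting vertex, and have total weight at least $e^{-Cp^2}$. Their length is at least
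\[
p^2(\xi/w_0)^{4/3}\ge cR^2\xi^{-2/3}=c\eta^{-2/3}kT .
\]
Choose $\eta$ so that this is at least $kT$.

Cut the first $kT$ vertices into $k$ walks of length $T$. Given the set of these walks, there are at most $3^k$ possibilities for their order, because each starts next to the end of the previous one. The possible discarded parts have weight at most $R^{C_0}$. By \eqref{eq:sizes},
\[
Y_{k,T}(R)\ge3^{-k}R^{-C_0}e^{-Cp^2}\ge\exp(-CR^2\rho^3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dense}]
Let $C$ be the constant in Theorem \ref{thm-solution}. Apply that theorem with $k=1$ and $T=\lfloor R^2\sqrt{s/(2C)}\rfloor$. For small $s$ and large $R$,
\begin{equation}\label{eq:Xi}
\log\Xi_R(s)\ge(s\rho-C\rho^3)R^2\ge2c_2s^{3/2}R^2,
\end{equation}
with an absolute constant $c_2>0$. By Theorem \ref{thm-input}(a), for every $u>0$,
\begin{equation}\label{eq:short}
\sum_{|\omega|\le uR^2}(e^s/\mu)^{|\omega|}\le R^{C_0}e^{suR^2}.
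\end{equation}
With $u=c_2s^{1/2}$, this is negligible compared with $\Xi_R(s)$. Both lower bounds follow.

Now take $m=\lfloor1/(2s)\rfloor$, $\delta=\eps/10$ and $\theta=\frac12$. A walk of length $t$ has $n\ge2st-1$ segments. By Proposition \ref{prop-compress}, the walks with at least $\theta n$ bad segments contribute at most
\[
CR^2m^C\sum_{t\ge1}e^{1-st}=C(s)R^2
\]
to $\Xi_R(s)$. This is negligible by \eqref{eq:Xi}. For every other walk, counting cells gives $n/2\le m^{6\delta}\cdot CR^2m^{-3/2}$. Hence
\[
|\omega|\le m(n+1)\le\tfrac12s^{1/2-\eps}R^2
\]
for small $s$ and large $R$. This proves (ii), and together with \eqref{eq:short} it proves (i).
\end{proof}

\begin{remark}
In the last proof $\theta$ and $\delta$ may be arbitrarily small. Thus most stretches of $1/(2s)$ monomers have diameter $s^{-3/4+o(1)}$ and are not crowded. This is the blob picture of de Gennes \cite{dG79}.
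\end{remark}

\section{Proofs of Propositions \ref{prop-compress} and \ref{prop-stretch}}\label{sec-upper}

\begin{proof}[Proof of Lemma \ref{lem-reflect}]
Fix the initial and final ports of each of the $Jq$ crossings. There are at most $(2r+2)^{2Jq}$ choices. Let $X$ be the weight of the configurations with these ports. Since the annuli are disjoint, each configuration consists of $Jq$ disjoint crossings.

The reflections in the two sides of the wedge preserve the lattice. They generate a group of order six, and the six images of the wedge tile the plane. Choose any six configurations with the given ports, and map one into each image. Ports match along the common sides, so the crossings close up into $Jq$ disjoint polygons around the apex. These polygons determine the six configurations, and their weight is the product of the six weights. By Theorem \ref{thm-input}(c),
\[
X^6\le\exp\big(C\log r-c(Jq)^2/\log r\big).
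\]
Take sixth roots and sum over the ports.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-compress}]
There are $n$ segments and at most $k$ remainders. Fix the first vertex of each of these parts. Such a vertex is either prescribed or within distance $m$ of the first vertex of the preceding segment, so there are at most $m^{3n}$ choices. Given its first vertex, each part ranges over a set of weight at most $m^{C_0}$.

\emph{Case 1: at least $\theta n/2$ segments are irregular.} By Theorem \ref{thm-input}(b), these tuples have weight at most
\[
m^{3n}\,2^n\,m^{C_0(n+k)}\,m^{-A\theta n/2}.
\]
This is at most $m^{C_0k}e^{-n}$ for a suitable $A=A(\theta)$.

\emph{Case 2: at least $\theta n/2$ segments are crowded but not irregular.} Apply Lemma \ref{lem-wedge} to each such segment, with $g=\lfloor m^{3/4-\delta}/100\rfloor$. The segment contains a crossing of a wedge, and lies within distance $3m^{3/4+\delta}\le m$ of its apex. Since the apex belongs to $\mathbb T_g$, at most $Cm^{4\delta}$ wedges are possible for the segments that start in a given cell. Crowded segments start in at most $nm^{-6\delta}$ cells. So at most $Cnm^{-2\delta}$ wedges occur in all.

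Put $J=\lceil m^\delta\rceil$. For each wedge, discard fewer than $J$ of its segments, so that the number left is a multiple of $J$. This discards at most $Cnm^{-\delta}\le\theta n/4$ segments. At least $\theta n/4$ remain, and we call these selected.

We now also fix which segments are selected, and the wedge of each. There are at most $(1+Cm^{4\delta})^n\le m^n$ choices. Divide the selected segments of each wedge, in their natural order, into groups of $J$. The segments of a group consist of $J$ disjoint crossings and $2J$ other walks, possibly empty. By Lemma \ref{lem-reflect} with $q=1$ and $r=m$, each group ranges over a set of weight at most
\[
m^{2C_0J}\,m^{CJ}\exp(-cJ^2/\log m).
\]
There are at least $\theta n/(4J)$ groups. Dropping all other constraints, we bound the weight in Case 2 by
\[
m^{C(n+k)}\exp\big(-c\theta nm^\delta/\log m\big).
\]
For large $m$ this is at most $m^{Ck}e^{-n}$.
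\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-stretch}]
Put $\ell=m^{3/4+\delta}$. Cut each walk into consecutive pieces, ending a piece as soon as its diameter reaches $\ell$. This leaves a remainder of smaller diameter, possibly empty. If there are $p$ pieces in all, the diameters of the walks sum to at most $(\ell+2)(p+k)$. So $p\ge n$.

Call a piece fast if its length is less than $m$. At most $n/2$ pieces are not fast, so at least $p/2$ are fast. A fast piece of length $t$ has $t>\ell$, and its diameter exceeds $t^{3/4+\delta}$. By Theorem \ref{thm-input}(b), summed over $t$, the fast pieces that can follow a given past have weight at most $m^{-A}$. Here $A$ is any fixed number and $m$ is large. For any other piece or remainder the corresponding weight is at most $m^{C_0}$.

There are at most $2^{p+k}$ ways to distribute the pieces among the walks, and $2^p$ ways to say which are fast. For large $A$, the total weight is therefore at most
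\[
\sum_{p\ge n}2^{2p+k}\,m^{C_0(p+k)}\,m^{-Ap/2}\le m^{Ck}e^{-n}.\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{prop-corridor}}\label{sec-corridor}

The arms of a star must fan out, but Theorem \ref{thm-input}(e) does not say that bridges can move sideways. The next lemma supplies this. We tilt a straight bridge by $60^\circ$ and turn its ends back inside two triangles. Crossings of triangles were used in \cite{GM20,KP23}, and joining paths while controlling the number of possible seams is a technique from \cite{KP23} and \cite[Section 4]{O1}.

\begin{lemma}\label{lem-block}
There are $c_1\in(0,1)$ and an integer $C_1\ge1$ with the following property. For each $r\ge1$ there are an integer $k(r)$ and a set $\mathcal G_r$ of bridges, of weight at least $c_1$. Each member has exactly $k(r)$ irreducible pieces, diameter at most $C_1r$, height at least $r$ and length at least $r^{4/3}$, and it ends at least $r$ to the right of its starting point.
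\end{lemma}

\begin{proof}
It is enough to treat large $r$, since for bounded $r$ we can use a fixed larger value and increase $C_1$.

Let $\gamma_k$ be the concatenation of $k$ independent irreducible bridges. The weight of a set of bridges with exactly $k$ pieces is the probability that $\gamma_k$ belongs to it. The law of $\gamma_k$ is invariant under left--right reflection. By Theorem \ref{thm-input}(e) and Markov's inequality, for $t\ge1$,
\begin{align}
P(\diam\gamma_k>t)&\le kE[D\wedge t]/t\le Ckt^{-3/4},\label{eq:D}\\
P(\operatorname{height}\gamma_k\le t)+P(|\gamma_k|\le t^{4/3})&\le C\exp(-ckt^{-3/4}).\label{eq:H}
\end{align}

\emph{Step 1: straight bridges.} Fix a small absolute constant $\eta>0$, and let $\eta r^{3/4}\le k\le2\eta r^{3/4}$. By \eqref{eq:D} and \eqref{eq:H}, with probability at least $\frac12$ the bridge $\gamma_k$ has diameter at most $r/10$ and height at least $\eta^2r$. Prescribing that its horizontal displacement is nonnegative, or that it is nonpositive, leaves probability at least $\frac14$.

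Concatenate $q=\lceil3\eta^{-2}\rceil$ such bridges, each time choosing the sign that points toward the vertical axis through the starting port. The result stays within distance $r/5$ of this axis, and its height is between $3r$ and $Cr$. Each $k$ contributes weight at least $4^{-q}$, and different values of $k$ give different numbers of pieces. So these bridges have total weight at least $cr^{3/4}$.

Rotate them clockwise by $60^\circ$, and call the resulting set $\mathcal B$. Its members have axis direction $(\sqrt3/2,1/2)$. They run between lattice lines perpendicular to this direction, which we call oblique lines.

\emph{Step 2: turning the ends.} Let $a=(a_x,a_y)$ be the starting port of the members of $\mathcal B$. For odd $\ell\in[r,2r]$, consider the equilateral triangle of side $\ell$ whose base lies on the oblique line through $a$ and is centered at $a$. Place it on the side of that line opposite to $\mathcal B$. It has a horizontal side at height $a_y-\sqrt3\ell/4$, and all its points satisfy
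\begin{equation}\label{eq:tri}
x\le a_x+\ell/4,\qquad|y-a_y|\le\sqrt3\ell/4 .
\end{equation}
Among the paths from $a$ inside the triangle, let those returning to the base have weight $A'$, and let those ending on the other two sides have weight $E'$. The boundary identity of Duminil-Copin and Smirnov \cite{DCS12} (see also \cite[Lemma 2.1]{O3}) reads
\[
\cos(3\pi/8)A'+\cos(\pi/8)E'=1 .
\]
Since $A'\le A_\ell$, Theorem \ref{thm-input}(d) gives $E'\ge B_\ell$. By symmetry, half of $E'$ comes from paths ending on the horizontal side. Let $\mathcal T$ be the set of these paths, for all odd $\ell\in[r,2r]$. Then $\wt(\mathcal T)\ge cr^{3/4}$.

Take a member of $\mathcal B$, with final port $b$. Attach a member of $\mathcal T$ at $a$, traversed backwards. Attach another at $b$, rotated by $180^\circ$. The oblique lines through $a$ and $b$ separate the three parts, so the result $\gamma$ is a path. By Step 1,
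\[
b_y-a_y>r,\qquad b_x-a_x>2r,
\]
and the middle part lies between the heights $a_y-r/5$ and $b_y+2r/5$. Since $\frac25<\frac{\sqrt3}4<\frac12$, it follows from \eqref{eq:tri} that $\gamma$ is a bridge. Its height and its displacement to the right are at least $r$, and its diameter is at most $Cr$. Let $\mathcal S$ be the set of bridges obtained in this way, translated to start at a fixed port.

\emph{Step 3: multiplicity.} Let $\nu(\gamma)$ be the number of triples that produce $\gamma$. Then
\[
\sum_\gamma\wt(\gamma)\nu(\gamma)=\wt(\mathcal T)^2\wt(\mathcal B).
\]
A triple is determined by $\gamma$ and two oblique lines that $\gamma$ crosses exactly once. Given two triples for the same $\gamma$, cut $\gamma$ at all four lines. The first and last parts are copies of members of $\mathcal T$. The three middle parts are rotated bridges of height at most $Cr$, or are empty. Hence
\[
\sum_\gamma\wt(\gamma)\nu(\gamma)^2\le4!\,\wt(\mathcal T)^2\Big(1+\sum_{j\le Cr}B_j\Big)^3\le C\wt(\mathcal T)^2r^{9/4}.
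\]
By the Cauchy--Schwarz inequality,
\[
\wt(\mathcal S)\ge c\,\wt(\mathcal T)^2\wt(\mathcal B)^2r^{-9/4}\ge cr^{3/4}.
\]

\emph{Step 4: fixing the number of pieces.} By \eqref{eq:H}, the members of $\mathcal S$ with more than $Kr^{3/4}$ pieces have weight at most $Cr^{3/4}e^{-cK}$. Fix a large $K$. Then, for some $k\le Kr^{3/4}$, the members with exactly $k$ pieces have weight at least $c/K$.

Append $\lceil Kr^{3/4}\rceil$ further pieces to these. By \eqref{eq:D}, \eqref{eq:H} and symmetry, with probability at least $\frac14$ the appended part has length at least $r^{4/3}$, diameter at most $Cr$, and nonnegative horizontal displacement. The resulting bridges form $\mathcal G_r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-corridor}]
We add the blocks one at a time. Suppose that the current port is $(x,y)$, and put $r=w(y)/w_0$ and $d=x-\phi(y)$. If $d\le0$, append a member of $\mathcal G_r$. Otherwise append the mirror image of one. This gives (ii).

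Along the block, $\phi$ changes by at most $r$. So the block changes $d$ by an amount in $[0,2C_1r]$ in the first case, and in $[-2C_1r,0]$ in the second. Since $d$ starts at zero and $r$ is nondecreasing, induction gives $|d|\le2C_1r$ at the start of each block. Every point $(x',y')$ of the block then satisfies
\[
|x'-\phi(y')|\le2C_1r+C_1r+r\le w(y)/4\le w(y')/4,
\]
which gives (i).

The number of irreducible pieces in each block is determined by the earlier blocks. So the bridge determines its blocks, and the total weight is at least $c_1^p$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem-wedge}}

\begin{proof}
Take the six supporting lines of $\omega$ that are parallel to lattice lines. They bound a convex hexagon, some of whose sides may be single points, and $\omega$ touches every side. The perimeter is at least $2D$, and opposite sides are at distance at most $D$. So the longest side has length $b\in[D/3,2D/\sqrt3]$. After a rotation of the lattice we may assume that it is the bottom side.

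The two neighboring supporting lines meet at a point $v_0$, at distance $\sqrt3b/2>0.28D$ below the bottom side. They bound a sector $V_0$ of angle $60^\circ$ that contains $\omega$. The point $v_0+(0,4g)$ is at distance $2g$ from both sides of $V_0$. Choose $v\in\mathbb T_g$ within distance $g$ of this point, and let $V$ be the translate of $V_0$ with apex $v$. Then $V$ is a wedge contained in the interior of $V_0$.

Every point of $\omega$ is at least $0.28D-5g>D/5$ higher than $v$, and is within distance $D+b+5g\le3D$ of $v$. In the open half-plane above $v$, the complement of $V$ has two components. The walk visits both, because it touches both sides of $V_0$. Therefore it contains a crossing of $V$.
\end{proof}

\end{document}
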